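\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\pay}{\operatorname{pay}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\title{Approximating $k$-TSP and $k$-Stroll below 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-Traveling Salesman Problem ($k$-TSP) asks for a shortest tour through a given root and at least $k$ of the $n$ vertices of a symmetric metric. Its path version, $k$-Stroll, prescribes both end vertices. We give deterministic $(2\sqrt2-1+\eps)$-approximation algorithms for both problems, for every constant $\eps>0$; here $2\sqrt2-1<1.829$. The best previous ratios are $2$ for $k$-TSP, due to Garg (2005), and $2+\eps$ for $k$-Stroll, due to Chaudhuri, Godfrey, Rao and Talwar (2003). We build on the refinement argument with which Li recently reduced Asymmetric Path TSP to Asymmetric TSP. We show that in a symmetric metric it applies even when the set of visited vertices is unknown, and we use it twice. It finds cheap cycles that replace parts of the doubled tree of a primal-dual algorithm, and it removes additive errors proportional to the diameter, which lets us reach the prescribed number of vertices with no further loss.
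\end{abstract}

\section{Introduction}

\subsection{The problem and our results}

An instance of the \emph{$k$-Traveling Salesman Problem} ($k$-TSP) consists of a symmetric metric on $n$ vertices, a root $s$, and an integer $k\le n$. The task is to find a shortest tour that contains $s$ and visits at least $k$ vertices. For $k=n$ this is metric TSP, which has a ratio below $\frac32$~\cite{KKO24}. For general $k$, the best ratio known to us is the ratio $2$ that Garg~\cite{Gar05} obtained in 2005 by doubling a tree. We show that the factor $2$ can be beaten.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a deterministic polynomial-time $(2\sqrt2-1+\eps)$-approximation algorithm for $k$-TSP.
\end{theorem}

The number $k$ is part of the input, and the tour visits at least $k$ vertices. The degree of the polynomial depends on $\eps$ and is very large.

\paragraph{Main idea.}
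Li~\cite{Li26a} showed that the vertex set can be divided repeatedly so that a given path enters each set only a constant number of times, while the final sets have a negligible total diameter. The point of the proof is that the cost of the edges cut by a division pays for the growth of the number of entries. A dynamic program then recovers the cut edges exactly and calls an approximation algorithm inside the final sets.

We draw two consequences for $k$-TSP. First, it suffices to approximate the problem up to an additive constant multiple of the diameter. Second, call a path \emph{regular} if each of its subpaths is at most a constant times as long as its diameter. Almost all of the cost of a regular path lies in cut edges, so the dynamic program is an approximation scheme for such paths. We show that an optimum solution splits into regular paths that can be closed into cycles almost for free. A primal-dual algorithm can therefore search for such cycles and traverse them once, where it would otherwise traverse tree edges twice.

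\paragraph{More general results.}
In \emph{$k$-Stroll}, two vertices $s$ and $t$ are given, and the task is to find a shortest $s$-$t$ walk that visits at least $k$ distinct vertices. The case $s=t$ is $k$-TSP.

\begin{theorem}\label{thm:stroll}
For every constant $\eps>0$, there is a deterministic polynomial-time $(2\sqrt2-1+\eps)$-approximation algorithm for $k$-Stroll.
\end{theorem}

Trying all end vertices gives the same ratio for the unrooted versions. Replacing vertices by copies gives it for the quota versions with polynomially bounded integer prizes.

\subsection{Related work}

\paragraph{$k$-TSP and $k$-Stroll.}
These problems have developed together with $k$-MST, which asks for a cheapest tree on $k$ vertices. Blum, Ravi and Vempala~\cite{BRV99} found the first constant ratio. Garg~\cite{Gar96} obtained $3$, Arora and Karakostas~\cite{AK06} obtained $2+\eps$, and Garg~\cite{Gar05} obtained $2$, for both $k$-MST and $k$-TSP. Chaudhuri, Godfrey, Rao and Talwar~\cite{CGRT03} obtained $2+\eps$ for $k$-Stroll. All these algorithms use the moat growing of Goemans and Williamson~\cite{GW95}, and so does ours.

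\paragraph{Prize-Collecting TSP.}
When unvisited vertices incur penalties, ratios below $2$ are known, most recently $1.599$ by Blauth, Klein and N\"agele~\cite{BKN} and $1.556$ by Li~\cite{Li26b}. These guarantees allow the penalty to grow as well, so they do not control the number of visited vertices.

\paragraph{Guessing edges.}
Blum et al.~\cite{BCKLMM07} guessed edges of an optimum path at distance levels by dynamic programming. Traub, Vygen and Zenklusen~\cite{TVZ22} used guessed edges to reduce Path TSP to TSP, and Li~\cite{Li26a} obtained the asymmetric reduction. Sections~\ref{sec:levels} and~\ref{sec:dp} follow~\cite{Li26a}, with one change. There, the sets are enumerated with the help of a known cheap path through all vertices. No such path need exist in $k$-TSP. We show that in a symmetric metric the sets are intersections of constantly many annuli.

\paragraph{Improving on moat growing.}
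Improving a tree by contracting cheap components goes back to Zelikovsky's work on Steiner trees~\cite{Zel93}, and our regular paths play the role of the restricted components of Borchers and Du~\cite{BD97}. Moat growing was combined with such improvements for Steiner Forest by Ahmadi et al.~\cite{AGHJM25} and by Gupta and Traub~\cite{GT25}. To reach $k$ vertices, we move in small steps between two runs of a primal-dual algorithm. This idea comes from work on clustering by Ahmadian et al.~\cite{ANSW17} and, in the phase-by-phase form that we use, by Cohen-Addad et al.~\cite{CGLSS25}. The last interpolation is in the spirit of~\cite{Gar96,Gar05}.

\subsection{Overview of the approach}

Let $L$ be the cost of an optimum path. In this overview we ignore factors $1+O(\eps)$ and constant multiples of the diameter.

\paragraph{Where the factor 2 comes from.}
Every vertex gets a budget $\lambda$, which it spends on growing moats. A doubled tree costs at most $4$ per unit spent by its vertices. The vertices of the optimum path spend at most $L/2$, because the path enters and leaves their moats. For the right $\lambda$, this gives the bound $2L$.

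\paragraph{Cycles and refunds.}
A cycle that meets moats of total weight $w$ saves $4w$ in the doubled tree. Fix $\theta<1$. While the moats grow, we reserve a cycle whenever it costs at most $4\theta$ times the weight of the unclaimed moats that it meets. The cycle claims these moats, and a fraction $1-\theta$ of their weight is refunded to vertices in them. The resulting tour still costs at most $4$ per unit of net spending.

The optimum path splits into cycles of the kind that we can search for. Since none of them remains cheap enough to be reserved, at most $L/(4\theta)$ of the spending of its vertices stays unclaimed. Four times their net spending is therefore at most
\[
 4\theta\cdot\frac L2+4(1-\theta)\cdot\frac L{4\theta}=\Bigl(2\theta+\frac1\theta-1\Bigr)L,
\]
which is $(2\sqrt2-1)L$ for $\theta=1/\sqrt2$.

\paragraph{Reaching $k$ vertices.}
A tiny change of $\lambda$ may change all later cycles, so a search over $\lambda$ alone does not suffice. We reserve cycles only at geometrically increasing times, and a cycle reserved at time $\tau$ costs $O(\tau)$. We can then afford a constant number of wrong decisions at each of these times. This freedom lets us keep two almost identical runs, one giving fewer than $k$ vertices and one giving at least $k$, and interpolate between them at the end.

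\section{The setting and fragments}\label{sec:prelim}

Let $c$ be a symmetric rational metric on a set $V$ of $n$ vertices. Distinct vertices may have distance zero. For $U\subseteq V$, let $\diam(U)$ be its diameter and $c(v,U)=\min_{u\in U}c(v,u)$. The cost $c(P)$ of a walk $P$ counts edges with multiplicity, and in set expressions $P$ stands for its vertex set. A \emph{cycle} is a closed walk without repeated vertices, apart from its return. A cycle on one vertex costs zero, and a cycle on two vertices uses its edge twice. Shortcutting turns a closed walk into a cycle on the same vertices at no extra cost.

A \emph{fragment} of $P$ in $U$ is a maximal consecutive part of $P$ inside $U$, possibly a single vertex. Let $r_P(U)$ be the number of fragments, $P[U]$ the multiset of their edges, and $d_P(U)=\diam(P\cap U)$. A path is \emph{$R$-regular} if each of its subpaths $F$ satisfies $c(F)\le R\diam(F)$.

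An \emph{annulus} is a set $\{v:\sigma<c(z,v)\le\sigma'\}$ with $z\in V$ and real $\sigma,\sigma'$. An \emph{$m$-cell} is an intersection of at most $m$ annuli. There are $n^{O(m)}$ $m$-cells, and $V$ is one of them.

Given prizes $\pi\colon V\to\mathbb Z_{\ge0}$, the \emph{prize} of a family of walks is the total prize of the distinct vertices on it. An \emph{$(\alpha,\Gamma)$-oracle}, for $\alpha\ge1$, receives a nonempty set $U$ and an integer $q\le\pi(U)$. It returns a cycle in $U$ of prize at least $q$ and cost at most $\alpha L+\Gamma\diam(U)$, where $L$ is the minimum cost of a walk in $U$ of prize at least $q$, with arbitrary end vertices.

The only approximation result that we use without proof is Garg's~\cite{Gar05}: in a graph with nonnegative edge costs, a tree on at least $q$ vertices of at most twice the minimum cost can be found in deterministic polynomial time. Replace each vertex $v$ by $\pi(v)$ copies and double the tree. This gives a $(4,0)$-oracle whose running time is polynomial in the input size and $\pi(V)$.

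\section{Dividing along levels}\label{sec:levels}

A \emph{refinement tree} is a rooted binary tree of vertex sets with root $V$, in which the two children of an inner node partition it.

\begin{theorem}[the structural theorem]\label{thm:structure}
Let $0<\eta\le1$ and $B=\lceil(4/\eta)^{\exp(12/\eta)}\rceil$. For every walk $P$, there is a refinement tree whose nodes are $B^2$-cells $U$ with $1\le r_P(U)\le B$, and whose set $\cU$ of leaves satisfies
\begin{equation}\label{eq:stop}
 \sum_{U\in\cU}r_P(U)\,d_P(U)\le\eta\,c(P).
\end{equation}
\end{theorem}

Apart from its last paragraph, the proof is the argument of Li~\cite{Li26a}.

\begin{proof}
We start with the root and maintain a bound $b$ on the number of fragments in all nodes. Initially $b=1$. Suppose that~\eqref{eq:stop} fails; then $c(P)>0$.

In each leaf $U$ with $d_P(U)>0$, choose an end $z$ of a pair of vertices of $P\cap U$ at distance $d_P(U)$. Give $v\in U$ the height $c(z,v)$. A \emph{level} $\sigma\in[0,d_P(U))$ separates the vertices of height at most $\sigma$ from the others, and both sides meet $P$. Let $\chi_U(\sigma)$ be the number of edges of $P[U]$ that cross it. By the triangle inequality, an edge $e$ crosses levels of measure at most $c(e)$. Hence the edges that cross some level in a set $\Sigma$ cost at least $\int_\Sigma\chi_U$.

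\emph{Free step.} If $\chi_U(\sigma)=0$ for some $U$ and $\sigma$, divide $U$ at $\sigma$. Each fragment goes entirely to one child, so both children have fewer fragments than $U$.

\emph{Paid step.} Otherwise all crossing numbers are positive. Since~\eqref{eq:stop} fails, the levels of all leaves have total measure more than $\eta c(P)/b$. Those with crossing number above $2b/\eta$ have measure at most $\eta c(P)/(2b)$. The others fall into at most $\log_2(4b/\eta)$ ranges $[h,2h)$, where $h$ is a power of two. Choose the range of largest total measure.

In each leaf $U$, the function $\chi_U$ is constant between consecutive heights of $P\cap U$. Take one level from each such interval on which $\chi_U\in[h,2h)$. Divide $U$ at the lowest of these levels, then the upper child at the next one, and so on. Every new node is the intersection of $U$ with one annulus and is bounded by at most two chosen levels. Each of its fragments starts a fragment in $U$ or follows an edge that crosses one of these two levels. So we may replace $b$ by $b+4h$.

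The edges cut in this step have cost
\[
 E\ge\frac{h\,\eta\,c(P)}{2b\log_2(4b/\eta)}.
\]
For the concave function $\psi(b)=\ln\ln(4b/\eta)$, this gives
\[
 \psi(b+4h)-\psi(b)\le\frac{4h}{b\ln(4b/\eta)}\le\frac{12E}{\eta\,c(P)}.
\]
No edge of $P$ is cut twice. Thus $\psi(b)\le\psi(1)+12/\eta$, and $b\le B$ throughout. Every step separates vertices of $P$, so the process ends, and then~\eqref{eq:stop} holds.

It remains to count annuli. There are at most $B/4$ paid steps, and a step adds at most one annulus to the description of a node. Between two paid steps, a chain of nested sets undergoes at most $B-1$ free steps, since each of them lowers the number of fragments. So $(B/4+1)B\le B^2$ annuli suffice.
\end{proof}

\section{The dynamic program}\label{sec:dp}

Fix $\eta$ and $B$ as above, prizes $\pi$, and an $(\alpha,\Gamma)$-oracle. A \emph{state} $(U,M,q)$ consists of a $B^2$-cell $U$, a nonempty multiset $M$ of at most $B$ ordered pairs of vertices of $U$, and an integer $0\le q\le\pi(U)$. A solution of the state is a family of walks in $U$ of prize at least $q$, one joining each pair. We process the cells by increasing size and keep, for each state, the cheapest of the following solutions.

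\emph{Local candidates.} Let $z$ be the first vertex of the first pair. For each ball $A=\{v\in U:c(z,v)\le\varrho\}$ with $\pi(A)\ge q$, call the oracle on $(A,q)$. Join each pair directly, and let the first walk begin with a trip from $z$ to the returned cycle, around it, and back.

\emph{Combinations.} For all states $(U_1,M_1,q_1)$ and $(U_2,M_2,q_2)$ with $U=U_1\mathbin{\dot\cup}U_2$ and $q=q_1+q_2$, arrange their stored walks into sequences in all possible ways. Link consecutive walks by edges, and accept the result if its pairs are those of $M$.

For constant $\eta$, the number of oracle calls and the remaining work are polynomial in the input size and $\pi(V)$.

\begin{lemma}[comparison with a walk]\label{lem:dp}
Let $P$ be an $s$-$t$ walk of prize $q$, and let $\cU$ be given by Theorem~\ref{thm:structure}. The walk stored for $(V,\{(s,t)\},q)$ costs at most
\[
 c(P)+(\alpha-1)\sum_{U\in\cU}c(P[U])+(\alpha+2\Gamma+3)\,\eta\,c(P).
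\]
\end{lemma}

\begin{proof}
Associate with each node $U$ the state given by the end vertices of the fragments of $P$ in $U$ and by $\pi(P\cap U)$. Let $U$ be a leaf, $r=r_P(U)$ and $d=d_P(U)$. The ball with $\varrho=d$ contains $P\cap U$ and has diameter at most $2d$. Linking the fragments gives a walk in it of cost at most $c(P[U])+rd$. So one local candidate costs at most
\[
 \alpha\bigl(c(P[U])+rd\bigr)+2\Gamma d+2d+rd\le\alpha c(P[U])+(\alpha+2\Gamma+3)rd.
\]
At an inner node, one combination links the walks of the two children by exactly the edges of $P$ between them. By induction, the root stores a walk whose cost is at most that of the edges of $P$ between different leaves plus the bounds for the leaves. Now use~\eqref{eq:stop}.
\end{proof}

\begin{corollary}[regular paths]\label{cor:regular}
Fix $R$ and $0<\eps\le1$. In time polynomial in the input size and $\pi(V)$, we can compute a set of cycles with the following property. Let $W$ be a closed walk from a vertex $z$ that uses the edges of an $R$-regular path $H$ in their order, interspersed with further edges of total cost $E$. Then some computed cycle contains $z$, has prize at least that of $W$, and costs at most $(1+\eps)c(H)+5E$.
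\end{corollary}

\begin{proof}
Use the $(4,0)$-oracle and $\eta=\eps/(3R+7)$, and shortcut the walks stored for all states $(V,\{(z,z)\},q)$. The edges of $H$ in one fragment of $W$ in a leaf $U$ form a subpath of $H$ of diameter at most $d_W(U)$. By~\eqref{eq:stop}, $\sum_Uc(W[U])\le R\eta\,c(W)+E$. Lemma~\ref{lem:dp} gives the bound $(1+\eps)c(W)+3E$, and $c(W)=c(H)+E$.
\end{proof}

\section{The local theorem and the proofs of Theorems~\ref{thm:main} and~\ref{thm:stroll}}

\begin{theorem}[the local theorem]\label{thm:local}
For every rational constant $0<\eps\le1/100$, there is a constant $\Gamma$ such that unit prizes admit a deterministic polynomial-time $(2\sqrt2-1+O(\eps),\Gamma)$-oracle. The constant in $O(\eps)$ is absolute.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:stroll}]
Run the dynamic program with unit prizes, this oracle, and $\eta=\eps/(\alpha+2\Gamma+3)$, where $\alpha$ is the ratio of the oracle. Return the cheapest walk stored for a state $(V,\{(s,t)\},q)$ with $q\ge k$, after shortcutting. By Lemma~\ref{lem:dp}, it costs at most $\alpha+\eps$ times the optimum. Rescaling $\eps$ proves both theorems.
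\end{proof}

Sections~\ref{sec:moats} to~\ref{sec:tour} prove Theorem~\ref{thm:local}. From now on, $(V,k)$ is the input of the oracle, $P$ is a shortest path on $k$ vertices, and $L=c(P)$. If some $k$ vertices have mutual distance zero, we return them. So we assume otherwise and scale the metric so that $\diam(V)=1$. We write $O(1)$ for quantities bounded by a function of $\eps$ alone. The goal is a cycle on $k$ vertices of cost at most $(2\sqrt2-1+O(\eps))L+O(1)$.

\section{Growing moats with refunds}\label{sec:moats}

Fix a rational $\theta$ within $\eps/10$ of $1/\sqrt2$, and set
\[
 K=\eps^{-6},\qquad\Lambda=4/\eps,\qquad\tau_i=(1+\eps)^i/n,\qquad\delta_i=\eps^5\tau_i\qquad(i\ge0).
\]
Let $J$ be the least index with $\delta_J\ge1$, and let $T=\tau_{J+2}$. Then $J=O(\log n)$ and $\sum_{j\le J+2}\tau_j=O(1)$. \emph{Round} $0$ is the time interval $[0,\tau_0]$. For $i\ge1$, round $i$ runs from $\tau_{i-1}$ to $\tau_i$ and has length $w_i=\eps\tau_{i-1}$. We also use a precision $\zeta=2^{-\mathrm{poly}(n)}\le(4n^2J^2)^{-1}$, which Lemma~\ref{lem:stable} fixes.

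\subsection{The process}

Fix an order of $V$ and a vertex $o$. The process runs from time $0$ to time $T$. It maintains a partition of $V$ into \emph{components}, initially singletons, and a nonnegative \emph{balance} for each vertex. Every vertex starts with balance $\lambda$, and $o$ gets $T+1$ in addition. Further deposits, described below, arrive at the times $\tau_i$. Balances at these times include the deposits.

A vertex is \emph{solvent} if its balance is positive. A component is \emph{active} if it has a solvent vertex, and the first such vertex is its \emph{payer}. Every active component $S$ raises a variable $y_S$ at unit rate, and the balance of its payer falls at unit rate. The \emph{load} of an edge is the sum of $y_S$ over the sets $S$ that contain exactly one of its ends. The edge is \emph{tight} if its load equals its cost. As soon as an edge between two components is tight, we merge them along it, breaking ties in a fixed order.

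Loads never exceed costs. Since $o$ is always solvent, there is only one component from time $1$ on. A set that meets a cycle $C$ either is crossed twice by $C$ or contains $C$. Hence, at time $\tau$,
\begin{equation}\label{eq:packing}
 \sum_{S:\,S\cap C\ne\emptyset}y_S\le c(C)/2+\tau.
\end{equation}
For $X\subseteq V$, let $\pay(X)$ be the total amount paid by its vertices, and $\ell(X)$ their total balance at time $T$.

\subsection{Bundles and plans}

An \emph{item} is a pair $(S,i)$ with $S\subseteq V$ and $1\le i<J$. Its weight $y_{S,i}$ is the increase of $y_S$ in round $i$. At most $2nJ$ items have positive weight. Let $x_{v,i}$ be the fraction of the \emph{next} round, $i+1$, during which $v$ is a payer. If $y_{S,i}>0$, then $S$ lies within one component in that round, so
\begin{equation}\label{eq:shares}
 \sum_{v\in S}x_{v,i}\le1.
\end{equation}
For a vector $a$ indexed by items, write $a(\cS)$ for its sum over a set $\cS$ of items, and $a(v,i)=\sum_{S\ni v}a_{S,i}$. Note that $y(v,i)\le w_i$.

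For $1\le j\le J$, a \emph{$j$-bundle} consists of
\begin{itemize}
\item a cycle $C$ with $c(C)\le\Lambda\tau_j$,
\item an \emph{anchor} $z\in C$ within distance $w_{j+1}$ of all vertices of $C$, and
\item a set $\cS$ of items $(S,i)$ with $i<j$ and $S\cap C\ne\emptyset$.
\end{itemize}
We refer to a bundle by its cycle. By~\eqref{eq:packing}, every $j$-bundle satisfies
\begin{equation}\label{eq:bundleweight}
 y(\cS)\le\Lambda\tau_j.
\end{equation}
A \emph{$j$-list} consists of at most $4nJ$ $j$-bundles with disjoint item sets, each with a \emph{strength} $\varphi\in(0,1]$. At most one of them has strength below $1$. We regard an absent bundle as having strength $0$. A \emph{plan} of length $m$ consists of $\lambda\in[0,T+1]$ and a $j$-list for each $1\le j\le m$; the later lists are empty. It is \emph{complete} if $m=J$.

A plan determines the deposits as follows. Let $a^j_{S,i}$ be $y_{S,i}$ times the product of $1-\varphi$ over the bundles in the first $j$ lists that contain $(S,i)$. This is the unclaimed weight after list $j$. A $j$-bundle of strength $\varphi$ \emph{claims} the amount $\gamma(C)=\varphi\,a^{j-1}(\cS)$. At time $\tau_j$ it deposits $\varphi\tau_j$ at its anchor. At time $\tau_{j+2}$ it gives each vertex $v$ the \emph{refund}
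\[
 (1-\theta)\,\varphi\sum_{(S,i)\in\cS:\ v\in S}a^{j-1}_{S,i}\,x_{v,i},
\]
rounded down to a multiple of $\zeta$. These amounts depend only on the process before $\tau_j$. By~\eqref{eq:shares}, the refunds of a bundle total at most $(1-\theta)\gamma(C)$. The cycle of a $j$-bundle is \emph{pending} at all times in $[0,\tau_{j+2}]$.

The process has $O(nJ)$ \emph{events}: merges, balances reaching zero, and ends of rounds. In our plans, $\lambda/(T+1)$ and all strengths are dyadic with polynomially many bits. So the distances, the times $\tau_i$ and the deposits have a common denominator with polynomially many bits. Each event at most doubles the denominator needed, and the process can be simulated exactly in polynomial time.

\begin{lemma}[effect of the deposits]\label{lem:deposits}
\leavevmode
\begin{enumerate}
\item[(a)] A vertex with a positive refund from a $j$-bundle of strength $1$ lies in an active component throughout round $j+2$.
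\item[(b)] If $v$ is solvent at some time in $[\tau,T]$, then at time $\tau$ its component is active or meets a pending cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex $v$ with a positive refund from a $j$-bundle $C$ lies in a set $S$ that meets $C$, with $y_{S,i}>0$ and $x_{v,i}>0$ for some $i<j$. From time $\tau_i$ on, its component therefore meets $C$.

(a) The anchor is solvent during $[\tau_j,2\tau_j)$, which contains rounds $j+1$ and $j+2$. All of $C$ is within distance $w_{j+1}$ of it. So by time $\tau_{j+1}$ its component contains $C$, and hence $v$.

(b) If $v$ is not solvent at time $\tau$, consider its first positive deposit after $\tau$. It comes from a $j$-bundle $C$ that is pending at time $\tau$. If $v$ is the anchor, we are done. Otherwise the deposit is a refund, and $v$ paid in round $i+1\le j$. Since $v$ has no balance between $\tau$ and the refund, it made this payment before $\tau$. Thus $\tau>\tau_i$, and the component of $v$ meets $C$.
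\end{proof}

\section{Finding cheap cycles}\label{sec:cycles}

A \emph{$j$-hook} is a $5K$-regular path $H$ with $\diam(H)\le2\delta_j$ and $c(H)\le3\tau_j/\eps$. Its \emph{capacity} is
\[
 \kappa(H)=\frac{(1+10\eps)\,(c(H)+14\tau_j)}{4\theta}.
\]
A pair $(v,i)$ is \emph{near} $H$ if $1\le i<j$ and $c(v,H)\le\eps^2w_i$. A nonnegative vector $p=(p_{v,i})_{v\in V,\,1\le i<j}$ is \emph{$j$-sparse} if, for every $j$-hook $H$, its sum over the pairs near $H$ is at most $\kappa(H)$. Lowering entries preserves this property. For a vector $0\le a\le y$ of available item weights, define
\[
 p(a)_{v,i}=x_{v,i}\,\bigl(a(v,i)-\eps w_i\bigr)_+ ,
\]
where $u_+=\max\{u,0\}$. A $j$-bundle is \emph{cheap} for $a$ if $c(C)+12\tau_j\le4\theta\,a(\cS)$.

\begin{lemma}[the search for a bundle]\label{lem:finder}
Given the process up to time $\tau_j$ and a vector $0\le a\le y$ on the items with $i<j$, a polynomial-time algorithm either correctly reports that $p(a)$ is $j$-sparse, or finds a $j$-bundle that is cheap for $a$ and uses only items with $a_{S,i}>0$.
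\end{lemma}

\begin{proof}
For $\xi\in(0,1)$, call $(v,i)$ with $1\le i<j$ \emph{selected} if $v$ is a payer at time $\tau_i+\xi w_{i+1}$. There are polynomially many different selections. Let $\bar a(v)\le\tau_j$ be the sum of $a(v,i)$ over the selected pairs with vertex $v$, and let $\pi(v)=\lfloor n\bar a(v)/(\eps\tau_j)\rfloor$.

For every selection and every $z\in V$, apply Corollary~\ref{cor:regular} with $R=5K$ in the ball of radius $w_{j+1}$ around $z$. For each resulting cycle $C$ through $z$, let $\cS$ consist of all items with $a_{S,i}>0$ and $S\cap C\ne\emptyset$. If this gives a cheap $j$-bundle with anchor $z$, return it. If it never does, report sparsity. For each item $(S,i)$ of positive weight, at most one pair $(v,i)$ with $v\in S$ is selected, so $a(\cS)\ge\bar a(C)$.

Suppose that a $j$-hook $H$ violates sparsity. For uniformly random $\xi$, the pair $(v,i)$ is selected with probability $x_{v,i}$. So for some $\xi$, the selected pairs near $H$ with $a(v,i)>\eps w_i$ have total weight $\sum a(v,i)$ above $\kappa(H)$. Take a minimal subset of them whose total weight $A$ exceeds $\kappa(H)$. Then $A\le\kappa(H)+\tau_j$.

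Let $W$ start at the first vertex $z$ of $H$, follow $H$, and return to $z$. For each pair in the subset, it makes a round trip to $v$ from the nearest vertex of $H$, at cost at most $2\eps^2w_i\le2\eps a(v,i)$. The edges added to $H$ cost at most $2\eps A+2\delta_j$. Also, $W$ stays in the ball around $z$, since $2\delta_j+\eps^2w_i\le w_{j+1}$. Hence the algorithm examines a cycle $C$ with
\[
 c(C)\le(1+\eps)c(H)+10\eps A+10\delta_j,\qquad a(\cS)\ge A-\eps\tau_j.
\]
Since $0.7\le\theta\le0.75$ and $\eps\le1/100$,
\[
 (4\theta-10\eps)A\ge4\theta(1-4\eps)\kappa(H)\ge(1+\eps)c(H)+14\tau_j.
\]
Therefore $c(C)+12\tau_j\le4\theta(A-\eps\tau_j)\le4\theta a(\cS)$. Finally,
$c(C)\le4\theta A\le(1+10\eps)(3/\eps+14)\tau_j+3\tau_j\le\Lambda\tau_j$.
So the algorithm finds a cheap bundle.
\end{proof}

Given a plan of length $j-1$, we build its \emph{greedy $j$-list} as follows. Start with $a=a^{j-1}$. While Lemma~\ref{lem:finder} finds a bundle, add it with strength $1$ and set $a$ to zero on its items. This takes at most $2nJ$ additions. Appending greedy lists up to index $J$ gives the \emph{completion} of a plan.

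We also need lists that are only almost greedy. A plan is \emph{valid} if each of its $j$-lists has the following two properties.
\begin{enumerate}
\item[(V1)] Summed over the list, $\sum\bigl(c(C)+12\tau_j-4\theta\gamma(C)\bigr)_+\le3\Lambda\tau_j$.
\item[(V2)] The vector $p(a^j)$, restricted to $i<j$, can be made $j$-sparse by lowering its entries by at most $3\Lambda\tau_j$ in total.
\end{enumerate}

\section{Adding up the refunds}\label{sec:refunds}

We first cover the optimum path by hooks. This cover is used only in the analysis.

\begin{lemma}[covering by hooks]\label{lem:hooks}
There is a collection of paths $H$, each a $j(H)$-hook for some $1\le j(H)\le J$, such that every pair $(v,i)$ with $v\in P$ and $1\le i<J$ is near one of them, and
\[
 \sum_Hc(H)\le(1+\eps)L,\qquad\sum_H\tau_{j(H)}\le\eps\sum_Hc(H)+T.
\]
\end{lemma}

\begin{proof}
Let $P_{-1}=P$. In step $j=0,\ldots,J$, divide $P_{j-1}$ into consecutive subpaths, called \emph{runs}. A run continues as long as the vertices are within distance $\delta_j$ of its \emph{start}, and the first vertex farther away starts the next run. A run is \emph{long} if it costs at least $K\delta_j=\tau_j/\eps$. To \emph{collapse} a run, skip all its vertices except the start. An edge created in this way joins two consecutive starts, so it is longer than $\delta_j$.

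In step $0$, collapse all runs. In step $j$ with $1\le j<J$, collapse the long runs. Call the result $P_j$. Step $J$ has a single run, since $\delta_J\ge1$. The edges of a run cost at most $2\delta_j$. So each long run of a step $j\ge1$ splits into edge-disjoint subpaths of cost between $K\delta_j$ and $(2K+2)\delta_j$. These subpaths form our collection, with $j(H)=j$. If the run of step $J$ is not long, we add it as well.

\emph{Cost.} Collapsing a long run of cost $E$ shortens the path by at least $E-\delta_j\ge(1-1/K)E$. This gives the first inequality. The second holds because every $H$, with at most one exception, costs at least $\tau_{j(H)}/\eps$.

\emph{Nearness.} Each $v\in P$ is within distance $\delta_0+\dots+\delta_i\le(1+\eps)\eps^4\tau_i\le\eps^2w_i$ of a vertex of $P_i$. That vertex is skipped in a later step or belongs to the run of step $J$. In both cases it lies on some $H$ with $j(H)>i$.

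\emph{Regularity.} Let $1\le i\le m<J$, and let $F$ be a subpath of $P_m$ with $\diam(F)\le\delta_i$. It contains no edge created in step $i$ or later. So it is a subpath of $P_{i-1}$ that uses no edge of a long run of step $i$. It contains at most one start of that step and thus meets at most two runs. Hence $c(F)\le(2K+1)\delta_i$.

Now let $F$ be a subpath of $H$ with at least one edge, and let $j=j(H)$. All edges of $P_0,P_1,\ldots$ are longer than $\delta_0$. So the least $i$ with $\diam(F)\le\delta_i$ satisfies $i\ge1$ and $\delta_i\le2\diam(F)$. If $i<j$, then $c(F)\le(2K+1)\delta_i$ by the previous paragraph. If $i\ge j$, then $c(F)\le c(H)\le(2K+2)\delta_i$. So $H$ is $5K$-regular, and it is a $j$-hook.
\end{proof}

\begin{lemma}[the final balance]\label{lem:balance}
Every valid complete plan satisfies
\[
 4\bigl(\lambda k-\ell(V)\bigr)\le(2\sqrt2-1+O(\eps))L+O(1).
\]
\end{lemma}

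\begin{proof}
Unmarked sums range over the pairs $(v,i)$ with $v\in P$ and $1\le i<J$. Put
\[
 Y=\sum x_{v,i}\,y(v,i),\qquad Y'=\sum x_{v,i}\,a^J(v,i).
\]
Closing $P$ into a cycle and applying~\eqref{eq:packing} gives
\begin{equation}\label{eq:Y}
 Y\le\sum x_{v,i}w_i\le\pay(P)\le L/2+O(1).
\end{equation}
Assign each pair to one hook of Lemma~\ref{lem:hooks} to which it is near. Since $a^J\le a^j$, property (V2) gives $\sum p(a^J)_{v,i}\le\sum_H\kappa(H)+\sum_j3\Lambda\tau_j$. With~\eqref{eq:Y}, it follows that
\begin{equation}\label{eq:Yprime}
 Y'\le\sum p(a^J)_{v,i}+\eps\sum x_{v,i}w_i\le(1+O(\eps))\frac L{4\theta}+O(1).
\end{equation}

Before rounding, the vertices of $P$ receive refunds of exactly $(1-\theta)(Y-Y')$. Rounding loses at most $1$. By~\eqref{eq:bundleweight}, the bundles of strength below $1$ contribute $O(1)$. Call refunds from bundles of strength $1$ \emph{full}. The full refunds to $P$ thus total at least $(1-\theta)(Y-Y')-O(1)$.

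Next consider the payments of $P$. Those in rounds $0$ and $1$ total at most $n\tau_1\le2$. Those in rounds $J+1$ and $J+2$ total at most $T$, since there is only one component. Every other payment is made in round $i+1$ for a pair $(v,i)$. If $y(v,i)=w_i$, it equals $(1+\eps)x_{v,i}\,y(v,i)$, so these payments total at most $(1+\eps)Y$. If $y(v,i)<w_i$, then $v$ was in an inactive component during round $i$ and had no balance just before $\tau_i$. Its payment in round $i+1$ is then at most its deposit at time $\tau_i$. By Lemma~\ref{lem:deposits}(a), this deposit includes no full refund. Altogether,
\[
 \ell(V)\ge\ell(P)\ge\lambda k+(1-\theta)(Y-Y')-(1+\eps)Y-O(1).
\]
By~\eqref{eq:Y} and~\eqref{eq:Yprime},
\[
 4\bigl(\lambda k-\ell(V)\bigr)\le4(\theta+\eps)Y+4(1-\theta)Y'+O(1)
 \le\Bigl(2\theta+\frac1\theta-1+O(\eps)\Bigr)L+O(1).
\]
The choice of $\theta$ gives the claim.
\end{proof}

\section{Two nearby plans}\label{sec:twins}

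Two plans of equal length are \emph{twins} if they differ only in $\lambda$, or only in the strength of one bundle, and the difference is at most $\zeta$. Their processes \emph{agree} at time $\tau$ if they have the same active components and the same payers.

\begin{lemma}[stability]\label{lem:stable}
For a suitable $\zeta=2^{-\mathrm{poly}(n)}$, the processes of any twins agree outside a set of times of measure at most $1/n$. Moreover, marking the second process by a tilde, for every $j$,
\[
 n\|a^j-\tilde a^j\|_1+T\|x-\tilde x\|_1\le\tau_0/4.
\]
\end{lemma}

\begin{proof}
The events of both processes cut $[0,T]$ into $O(nJ)$ intervals. Consider one of them, and let $\mu$ be the measure of the earlier times of disagreement. The loads of an edge differ by at most $2\mu$, and the payments of a vertex by at most $\mu$. For completed rounds, the values $y_{S,i}$ differ by at most $2n\mu$ in total, and each $x_{v,i}$ by at most $\mu/w_1$. Before rounding, every unclaimed weight and every refund is a sum of polynomially many products of one such $y_{S,i}\le T$ with factors in $[0,1]$, namely $1-\theta$, values $x_{v,i}$, strengths, and their complements. So at the start of the interval, all loads and balances differ by at most $E=N(\mu+\zeta)$, where $N=\mathrm{poly}(n)$ does not depend on $\zeta$.

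We claim that the processes agree on the interval if it is longer than $E$. Let $S$ be active in the first process, with payer $v$. At the start of the interval, the balance of $v$ and the slack of every edge leaving $S$ exceed $E$. So in the second process $v$ is solvent and no edge leaving $S$ is tight. Components are connected by tight edges, so the component $S'$ of $v$ in the second process is active and contained in $S$. By the same argument with the roles exchanged, $S'$ is a union of components of the first process, and its payer is solvent there. Thus $S'=S$, and the payers are equal. The claim follows by symmetry.

Each interval therefore multiplies $\mu+\zeta$ by at most $N+1$. In the end, $\mu+\zeta\le(N+1)^{O(nJ)}\zeta$. The quantities in the lemma are at most $\mathrm{poly}(n)(\mu+\zeta)$, so a suitable $\zeta$ exists.
\end{proof}

\begin{lemma}[moving between two lists]\label{lem:walk}
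Let $\Pi$ and $\tilde\Pi$ be valid twins of length $j-1$, with greedy $j$-lists $\cL$ and $\tilde\cL$. In polynomial time, we can find a sequence of $j$-lists from $\cL$ to $\tilde\cL$ in which each step adds or removes one bundle. Appending any of them to $\Pi$ gives a valid plan. The same holds for the lists between two consecutive ones, in which the added or removed bundle has any strength in $(0,1)$.
\end{lemma}

\begin{proof}
All weights refer to $a=a^{j-1}$ in the process of $\Pi$. Say that a set of bundles \emph{blocks} if $p(a')$ is $j$-sparse, where $a'$ is $a$ with the items of these bundles set to zero. The list $\cL$ blocks, and so does every superset of a blocking set.

We insert the bundles $\tilde C$ of $\tilde\cL$ one by one. While some bundle $C$ of the current list shares an item with $\tilde C$, remove $C$. After each removal, use Lemma~\ref{lem:finder} to add cheap bundles, one at a time, that avoid the items of the list and of $\tilde C$. Stop adding when it reports that the list together with $\tilde C$ blocks. When no conflict is left, add $\tilde C$; the list then blocks again. Bundles inserted from $\tilde\cL$ are never removed, since they are disjoint. In a last phase, remove all other bundles one by one. The number of steps is polynomial. Each list has at most $2nJ$ bundles from $\tilde\cL$ and at most $2nJ$ others.

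For (V1), bundles of strength $1$ that were found for $\Pi$ contribute nothing. Those from $\tilde\cL$ contribute at most $4\|a-\tilde a^{j-1}\|_1\le\tau_0$ together. One bundle of smaller strength contributes at most $(\Lambda+12)\tau_j$.

For (V2), every list before the last phase blocks after adding at most two bundles, $C$ and $\tilde C$. By~\eqref{eq:shares} and~\eqref{eq:bundleweight}, adding them lowers $p$ by at most $2\Lambda\tau_j$ in total. Every list in the last phase contains $\tilde\cL$. For $\tilde\cL$, the vector $p$ is within $\ell_1$-distance $\tau_0$ of the sparse vector for $\tilde\Pi$, by Lemma~\ref{lem:stable}. Finally, an intermediate strength leaves no more unclaimed weight than the smaller of the two lists.
\end{proof}

\begin{lemma}[finding twins]\label{lem:search}
Suppose that a polynomial-time rule classifies every complete plan as \emph{low} or \emph{high}. Classify the other plans by their completions. If the plan of length $0$ is low for $\lambda=0$ and high for $\lambda=T+1$, then we can find valid complete twins, one low and one high, in polynomial time.
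\end{lemma}

\begin{proof}
Bisection on $\lambda$ gives such twins of length $0$. It needs no monotonicity, since it keeps one low and one high end. Suppose that $\Pi$ is low and $\tilde\Pi$ is high, both of length $j-1$. Append the lists of Lemma~\ref{lem:walk} to $\Pi$, and end this sequence of valid plans with $(\tilde\Pi,\tilde\cL)$. Its first plan has the same completion as $\Pi$, and its last plan has the same completion as $\tilde\Pi$. So a low plan is followed by a high one. If these are the last two plans, they are twins. Otherwise they differ in one bundle, and bisection on its strength gives valid twins of length $j$.
\end{proof}

\section{From two plans to a tour}\label{sec:tour}

\subsection{Frames and closed sets}

A \emph{frame} assigns a \emph{label} $g(e)\in[0,\infty]$ to every edge and an \emph{expiry time} $f(v)\in[0,T]$ to every vertex, such that the edges of label at most $T$ connect $V$. Its tree $\cT$ is the minimum spanning tree for $g$, with ties broken in a fixed order. The \emph{clusters} at time $\tau$ are the connected components of the edges of label at most $\tau$. They are also the components of the edges of $\cT$ of label at most $\tau$. A vertex $v$ is \emph{live} at time $\tau$ if $f(v)\ge\tau$, and a cluster is live if it has a live vertex.

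A set $X$ is \emph{closed} if it is empty or connected in $\cT$, and it contains every $v$ whose cluster at time $f(v)$ meets $X$. Thus a closed set that meets a cluster contains all its live vertices. Intersections of closed sets are closed. So every set $Z$ has a smallest closed superset $\cl(Z)$, which we can compute by adding forced vertices.

In the next two lemmas, $X$ is closed, $1\le|Z|\le5$, and $D=\cl(X\cup Z)\setminus X$. Let $\nu(\tau)$ be the number of clusters at time $\tau$ with a live vertex in $D$. By closedness,
\begin{equation}\label{eq:live}
 \text{such a cluster is disjoint from $X$, and all its live vertices lie in $D$.}
\end{equation}
The following is the average-degree argument of~\cite{GW95} in this setting.

\begin{lemma}[degrees]\label{lem:degree}
The forest $\cT[D]$ has at most five trees. At each time $\tau$, there are at most $2\nu(\tau)+20$ pairs of an edge of $\cT[D]$ and a live cluster that contains exactly one of its ends.
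\end{lemma}

\begin{proof}
Let $X'=X\cup D$. Suppose that deleting an edge $e$ from $\cT[X']$ leaves a side $Q$ disjoint from $X\cup Z$. By minimality, $X'\setminus Q$ is not closed. So there is a vertex $v\in Q$ whose cluster at time $f(v)$ meets $X'\setminus Q$. This cluster contains both ends of $e$, and $f(v)\ge g(e)$.

If $X=\emptyset$, then $\cT[D]$ is one tree, which we root at a vertex of $Z$. Otherwise each tree of $\cT[D]$ is joined to $X$ by one edge, and we root it at the end of that edge. Each tree meets $Z$, since otherwise the previous paragraph gives a vertex $v\in D$ whose cluster at time $f(v)$ meets $X$. So there are at most five trees.

Contract the edges of $\cT[D]$ of label at most $\tau$, and call the contracted sets \emph{pieces}. Mark a piece if it contains a root, a vertex of $Z$, or a live vertex. A cluster disjoint from $X$ contains at most one piece. A piece in a cluster that meets $X$ contains a root. So every piece in a live cluster is marked, and by~\eqref{eq:live} at most $\nu(\tau)+10$ pieces are marked.

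Every leaf of the contracted forest is marked. Indeed, a leaf without a root or a vertex of $Z$ is a side $Q$ as above with $g(e)>\tau$, so it has a live vertex. In a forest whose leaves are all marked, the marked vertices have average degree at most $2$. This proves the bound.
\end{proof}

\subsection{The frames between two twins}

A complete plan $\Pi$ defines a frame $(g_\Pi,f_\Pi)$. Edges on the cycles of its bundles get label $0$. Every other edge along which components merged gets the time of the merge, and the remaining edges get $\infty$. The expiry time $f_\Pi(v)$ is the supremum of the times at which $v$ is solvent or lies on a pending cycle, or $0$ if there are none.

For complete twins $\Pi$ and $\tilde\Pi$, put $g_*=\min\{g_\Pi,g_{\tilde\Pi}\}$ and $f_*=\max\{f_\Pi,f_{\tilde\Pi}\}$. Their \emph{chain} passes through the frames
\[
 (g_\Pi,f_\Pi),\quad(g_*,f_\Pi),\quad(g_*,f_*),\quad(g_*,f_{\tilde\Pi}),\quad(g_{\tilde\Pi},f_{\tilde\Pi}),
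\]
changing one label or one expiry time in each step.

\begin{lemma}[cost of a set]\label{lem:cost}
For every frame in the chain of valid complete twins and every nonempty $D$ as above, we can compute in polynomial time a cycle with vertex set $D$ of cost at most $4\lambda|D|-4\ell(D)+O(1)$. Here $\lambda$ and $\ell$ refer to one of the twins, which depends only on the frame.
\end{lemma}

\begin{proof}
Let the frame be $(g,f)$. After exchanging the twins if necessary, $g\le g_\Pi$ and $f\ge f_\Pi$. Bundles, components and payments refer to $\Pi$ unless stated otherwise. Every component lies in a cluster, and every payer is live. Each cycle of a bundle lies in a cluster at time $0$, so it is contained in $D$ or disjoint from it. Below, $\sum_C$ ranges over the bundles with $C\subseteq D$, and $j$ is the index of $C$. At most one bundle of $\tilde\Pi$ is absent from $\Pi$. We call its cycle, which costs $O(1)$, the \emph{extra cycle}.

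Take the cycles of the bundles with $C\subseteq D$, and two copies of every edge of $\cT[D]$ that is on none of them. This is an Eulerian graph on $D$ with at most five connected components. We join these at cost at most $5$ and shortcut.

Consider a doubled edge $e$ that is not on the extra cycle. It caused a merge at time $g(e)$ in one of the two processes. Its cost is the integral over $[0,g(e))$ of the number of active components of that process that contain an end of $e$. During this time, the ends of $e$ lie in different clusters. When the processes agree, each of these active components lies in a live cluster. By Lemmas~\ref{lem:stable} and~\ref{lem:degree}, our cycle thus costs at most
\begin{equation}\label{eq:cost1}
 \sum_Cc(C)+4\int_0^T\nu(\tau)\,d\tau+O(1).
\end{equation}

To bound $\nu(\tau)$, let $\tau$ be a time of agreement that is not an expiry time, and let $v\in D$ be live. By the construction of the chain, one of the twins, say $\Sigma$, has $f(v)=f_\Sigma(v)$ and $g\le g_\Sigma$. By Lemma~\ref{lem:deposits}(b), the cluster of $v$ contains an active component or a pending cycle of $\Sigma$. Hence it contains the extra cycle, or a pending cycle of $\Pi$, or an active component that meets no pending cycle of $\Pi$. By~\eqref{eq:live}, the cycle lies in $D$ in the second case, and the payer lies in $D$ in the third.

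The number of active components with a payer in $D$ integrates to $\pay(D)$. Now let $(S,i)$ be an item of a bundle $C\subseteq D$. While $S$ is active in round $i$, it meets the pending cycle $C$, and its payer lies in $D$ by~\eqref{eq:live}. This time counts in $\pay(D)$ but not in the third case. All bundles together claim at most $y_{S,i}$ from this item. Therefore
\begin{equation}\label{eq:cost2}
 \int_0^T\nu(\tau)\,d\tau\le\pay(D)-\sum_C\gamma(C)+\sum_C\tau_{j+2}+O(1).
\end{equation}

If a $j$-bundle makes a positive deposit at $v\in D$, then its cycle lies in $D$. This is clear for the anchor. For a refund, $v$ and the vertices of the cycle are live and in one cluster at time $\tau_{j+2}$, so~\eqref{eq:live} applies. Hence
\begin{equation}\label{eq:cost3}
 \pay(D)\le\lambda|D|-\ell(D)+T+1+\sum_C\bigl(\tau_j+(1-\theta)\gamma(C)\bigr).
\end{equation}
Combining \eqref{eq:cost1}--\eqref{eq:cost3} and using $\tau_{j+2}\le2\tau_j$ bounds the cost by
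\[
 4\lambda|D|-4\ell(D)+\sum_C\bigl(c(C)+12\tau_j-4\theta\gamma(C)\bigr)+O(1).
\]
By (V1), the sum is at most $\sum_j3\Lambda\tau_j=O(1)$.
\end{proof}

\begin{lemma}[one step of the chain]\label{lem:step}
Let two frames, with closures $\cl$ and $\cl'$, differ in one label or one expiry time. We can find a set $Z\ni o$ with $|Z|\le5$ and $\cl'(\{o\})\subseteq\cl(Z)$.
\end{lemma}

\begin{proof}
It suffices to choose $Z$ so that $\cl(Z)$ is closed in the second frame. If the expiry time of $v$ changes, $Z=\{o,v\}$ does this.

If the label of $e$ changes, the two minimum spanning trees differ by at most one exchange. Let $Z$ consist of $o$, the ends of $e$, and the ends of the edge that enters the tree, if there is one. Then $\cl(Z)$ contains the whole fundamental cycle of the entering edge, so it is connected in the new tree. Suppose that the new cluster of $v$ at time $f(v)$ meets $\cl(Z)$. Take a path in this cluster, along edges of new label at most $f(v)$, from $v$ to its first vertex in $\cl(Z)$. It does not use $e$, so its labels are the same in both frames. Hence $v\in\cl(Z)$.
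\end{proof}

\subsection{Proof of the local theorem}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Call a complete plan low if $|\cl(\{o\})|<k$ in its frame, and high otherwise. For $\lambda=0$, only $o$ pays, so the total weight at time $\tau_j$ is $\tau_j$ and no bundle is cheap. Then $\cl(\{o\})$ consists of the vertices at distance zero from $o$, and the plan is low. For $\lambda=T+1$, every vertex has expiry time $T$, so $\cl(\{o\})=V$ and the plan is high.

Lemma~\ref{lem:search} gives valid complete twins, one low and one high. Somewhere in their chain, $|\cl(\{o\})|$ passes from below $k$ to at least $k$. Work in the frame on the lower side of this step, and take $Z$ from Lemma~\ref{lem:step}. Then $X=\cl(\{o\})$ and $D=\cl(X\cup Z)\setminus X$ satisfy
\[
 |X|<k\le|X|+|D|.
\]
Every vertex with a positive final balance in the twin of Lemma~\ref{lem:cost} has expiry time $T$ and hence lies in $X$. So $\ell(X)=\ell(V)$.

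Apply Lemma~\ref{lem:cost} first to the closed set $\emptyset$ and $\{o\}$, and then to $X$ and $Z$. We obtain a cycle on $X$ of cost at most $4\lambda|X|-4\ell(V)+O(1)$ and a cycle on $D$ of cost at most $4\lambda|D|+O(1)$. By averaging, some $k-|X|$ consecutive vertices of the second cycle form a path of cost at most $4\lambda(k-|X|)+O(1)$. Insert this path into the first cycle with two new edges. The result visits exactly $k$ vertices and costs at most $4(\lambda k-\ell(V))+O(1)$. By Lemma~\ref{lem:balance}, this is at most $(2\sqrt2-1+O(\eps))L+O(1)$. Undoing the scaling turns $O(1)$ into $\Gamma\diam(V)$.
\end{proof}

\section{Conclusion}

Both $k$-TSP and $k$-Stroll can be approximated within $2\sqrt2-1+\eps$. Li's refinement serves two purposes in the proof. It reduces the problems to the case of negligible diameter, and it yields an approximation scheme for a class of paths from which every solution can be assembled.

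A gap to the ratio for metric TSP remains. Our algorithm reserves cycles in order of their size, so a small cycle of poor quality can claim moats that a larger and better one would have used. It would be interesting to know whether a different order gives a better ratio, and whether $\frac32+\eps$ can be reached.

\section*{Statement on the use of AI}
This paper, including its proofs, was produced by Claude, a language model by Anthropic. The proofs have not been refereed or formally verified.

\end{document}
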